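\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\rann}{r.ann}
\DeclareMathOperator{\lann}{l.ann}
\DeclareMathOperator{\hdet}{hdet}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\newcommand{\D}{\mathcal D}

\begin{document}

\title[Noetherian Artin--Schelter regular algebras are domains]
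{Noetherian Artin--Schelter regular algebras are domains and satisfy Auslander's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every noetherian Artin--Schelter regular algebra, of any dimension and over any field, is a domain and a maximal order. We also prove the noncommutative Auslander conjecture of Chan, Kirkman, Walton and Zhang: if a semisimple Hopf algebra $H$ acts homogeneously and inner faithfully on such an algebra $A$ with trivial homological determinant, then $A\#H\cong\End_{A^H}(A)$. Both results come from a structure theorem that needs no grading. A noetherian twisted Calabi--Yau algebra is a finite product of prime rings, and it is the endomorphism ring of each faithful ideal that is stable under the Nakayama twist.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field. A connected graded, locally finite $k$-algebra $A$ is \emph{Artin--Schelter (AS) regular} of dimension $d$ if it has global dimension $d<\infty$ and, on both sides, $\Ext^i(k,A)$ is zero for $i\ne d$ and one-dimensional for $i=d$. As in \cite{RRZ,SG}, we do not include finite Gelfand--Kirillov dimension in the definition. It is automatic for noetherian AS-regular algebras \cite{SteZ}.

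An arbitrary $k$-algebra $A$ is \emph{twisted Calabi--Yau} of dimension $d$ if it has a finite resolution by finitely generated projective modules over $A^e=A\otimes_kA^{\op}$, and $\Ext^i_{A^e}(A,A^e)$ is zero for $i\neq d$ and is an invertible bimodule $U$ for $i=d$ \cite{RR1}. We call an ideal $I$ \emph{stable} if $IU=UI$. Every AS-regular algebra is twisted Calabi--Yau, with $U\cong A^\mu$ for a graded automorphism $\mu$, the \emph{Nakayama automorphism} \cite[Lemma 1.2]{RRZ}. Whenever $U\cong A^\mu$, an ideal $I$ is stable exactly when $\mu(I)=I$.

The Nakayama automorphism has been computed for many constructions, for instance by Shen and Guo \cite{SG} for graded Ore extensions of Koszul AS-regular algebras. Such computations are motivated by the structure theory of regular algebras and by their invariant theory. Here we use the duality that defines $\mu$ to settle basic problems in both subjects.

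\subsection*{Previous results}

AS-regular algebras of finite GK-dimension are conjectured to be noetherian domains \cite{AS,ATV}; see \cite[Question 3.3]{Ro} and the discussion following it. The domain property has remained open even for noetherian algebras. It is known for noetherian AS-regular algebras of dimension at most $4$ (Artin, Tate and Van den Bergh \cite{ATV}), for Auslander regular ones (Levasseur \cite{Lev}), and for those satisfying a polynomial identity (Stafford and Zhang \cite{StaZ}). Stafford \cite{Sta} proved that they are maximal orders if they are both Auslander regular and Cohen--Macaulay. Reyes and Rogalski \cite{RR2} suggested that indecomposable graded twisted Calabi--Yau algebras should be prime, and proved this for many algebras of dimension $2$.

Chan, Kirkman, Walton and Zhang \cite{CKWZ} conjectured that Auslander's theorem holds for semisimple Hopf actions with trivial homological determinant on noetherian AS-regular algebras. They proved this in dimension $2$. Bao, He and Zhang \cite{BHZ} reduced the Cohen--Macaulay case to a bound on an invariant called pertinency. Zhu \cite{Zhu} treated group actions and coactions on PI algebras. The recent preprint \cite{Per} studies finite group actions on AS-regular algebras, and semisimple Hopf actions on PI AS-regular algebras.

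\subsection*{New results}

Unless a side is specified, noetherian means left and right noetherian.

\begin{mainthm}\label{A}
Let $A$ be a twisted Calabi--Yau algebra.
\begin{enumerate}
\item If $A$ is left or right noetherian, then $A$ is a finite direct product of prime rings.
\item If $A$ is noetherian and $I$ is a stable ideal with zero annihilator, then the natural maps $A\to\End(I_A)$ and $A^{\op}\to\End({}_AI)$ are isomorphisms.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{B}
Let $A$ be an AS-regular algebra.
\begin{enumerate}
\item If $A$ is left or right noetherian, then $A$ is a domain.
\item If $A$ is noetherian, then $A$ is a maximal order in its quotient division ring.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{C}
Let $A$ be a noetherian AS-regular algebra. Let $H$ be a finite-dimensional semisimple Hopf algebra acting homogeneously and inner faithfully on $A$.
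\begin{enumerate}
\item The smash product $A\#H$ is prime.
\item If the homological determinant of the action is trivial, then the Auslander map
\[
A\#H\longrightarrow\End(A_{A^H}),\qquad a\#h\longmapsto\bigl(b\mapsto a(h\cdot b)\bigr),
\]
is an isomorphism of graded algebras.
\end{enumerate}
\end{mainthm}

These theorems assume no Auslander, Cohen--Macaulay, Koszul or PI condition, and place no restriction on the dimension or the field. Theorem~\ref{C}(2) is the conjecture of \cite{CKWZ}.

Brown and Goodearl asked whether a noetherian Hopf algebra of finite global dimension is semiprime \cite[Question 2.8]{Go}. Noetherian AS-regular Hopf algebras with bijective antipode are twisted Calabi--Yau \cite[Lemma 1.3]{RRZ}, so Theorem~\ref{A} answers the question for them.

\begin{maincor}
A noetherian AS-regular Hopf algebra with bijective antipode is a finite direct product of prime rings.
\end{maincor}

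We do not prove that AS-regular algebras of finite GK-dimension are noetherian. Theorem~\ref{B} shows that this is all that remains of the conjecture that they are noetherian domains. Some finiteness hypothesis is needed in Theorem~\ref{B}: Example~\ref{ex:zero} is a Koszul AS-regular algebra of dimension $3$, of exponential growth, that has zero divisors.

\subsection*{The method}

Over a commutative ring, the annihilator of a module with a finite resolution by finitely generated free modules is generated by an idempotent. This goes back to Auslander--Buchsbaum and Vasconcelos \cite{Va}. For an ideal, one can prove it by taking the trace of the identity map. Over a noncommutative ring the usual trace lies in $A/[A,A]$, which does not act on modules. We use Van den Bergh's duality \cite{VdB2} to obtain a trace in the \emph{centre} of $A$ instead. The construction is in the spirit of traces in bicategories \cite{PS}. A related duality for bimodules over division algebras was recently used for a different problem by Lauritzen and Thomsen \cite{LT}.

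\section{The central trace of a stable ideal}

In this section $A$ is any twisted Calabi--Yau algebra, of dimension $d$ and with invertible bimodule $U$. Bimodules are central over $k$, and $\D$ is the derived category of $A$-bimodules. A bimodule is \emph{right perfect} if, as a right module, it has a finite resolution by finitely generated projective modules.

Put
\[
\nu(Y)=U^{-1}\otimes_AY\otimes_AU .
\]
This is an exact autoequivalence of the category of bimodules. We identify $\nu(A)$ with $A$. For an ideal $J$, the bimodule $\nu(J)$ is then the unique ideal satisfying $JU=U\nu(J)$. So $\nu$ permutes the ideals of $A$, preserving inclusions and products, and its fixed points are the stable ideals. If $U=A^\mu$, with actions $a\cdot u\cdot b=au\mu(b)$, then $\nu(J)=\mu^{-1}(J)$. The algebra $A^{\op}$ is also twisted Calabi--Yau and has the same stable ideals.

Fix an injective resolution $A\to\mathcal E$ over $A^e$. Since $k$ is a field, its terms are injective as right $A$-modules. For a bimodule $M$ put
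\[
M^\vee=\Hom_{A^{\op}}(M,\mathcal E),\qquad (afb)(x)=af(bx).
\]
This complex of bimodules represents $\RHom_{A^{\op}}(M,A)$, the derived dual of $M$ as a right module.

\begin{lemma}\label{adj}
For right perfect bimodules $M$ and for $Y\in\D$ there is an isomorphism, natural in $M$ and $Y$,
\[
\Hom_\D(A,\,M^\vee\Lo_AY)\;\cong\;\Hom_\D(M,\,\nu(Y)).
\]
\end{lemma}

\begin{proof}
Write $T(Z)=A\Lo_{A^e}Z$. For $X,Y\in\D$ there are natural isomorphisms
\begin{equation}\label{cyc}
T(X\Lo_AY)\cong X\Lo_{A^e}Y\cong T(Y\Lo_AX).
\end{equation}
Indeed, replace $X$ and $Y$ by semifree resolutions over $A^e$. Up to the signed flip of the factors, each of the three complexes is then the quotient of $X\otimes_kY$ by the relations $xa\otimes y=x\otimes ay$ and $ax\otimes y=x\otimes ya$.

Since $A$ is perfect over $A^e$, we have Van den Bergh's duality \cite{VdB2}, natural in $Z\in\D$:
\begin{equation}\label{vdb}
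\RHom_{A^e}(A,Z)\cong\RHom_{A^e}(A,A^e)\Lo_{A^e}Z\cong T(U\otimes_AZ)[-d].
\end{equation}
Combining \eqref{cyc} and \eqref{vdb} gives
\begin{align*}
\Hom_\D(A,M^\vee\Lo_AY)&\cong H^{-d}\,T(U\otimes_AM^\vee\Lo_AY)\\
&\cong H^{-d}\,T(Y\otimes_AU\Lo_AM^\vee)\\
&\cong H^{-d}\,T(U\otimes_A\nu(Y)\Lo_AM^\vee)\\
&\cong\Hom_\D(A,\nu(Y)\Lo_AM^\vee).
\end{align*}
As $M$ is right perfect, the natural map $\nu(Y)\Lo_AM^\vee\to\RHom_{A^{\op}}(M,\nu(Y))$ is an isomorphism in $\D$. Finally, tensor--Hom adjunction gives
\[
\Hom_\D\bigl(A,\RHom_{A^{\op}}(M,\nu(Y))\bigr)\cong\Hom_\D(M,\nu(Y)).
\]
Each step is natural in $M$ and $Y$.
\end{proof}

\begin{proposition}\label{lift}
Let $J$ be an ideal such that $I=\nu(J)$ is right perfect. Let $\iota\colon I\to A$ and $j\colon J\to A$ be the inclusions, and let
\[
m\colon N=H^0(I^\vee\Lo_AJ)\longrightarrow H^0(I^\vee)=\Hom_{A^{\op}}(I,A)
\]
be the bimodule map induced by $j$. Then there is $t\in N$ such that
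\[
m(t)=\iota\qquad\text{and}\qquad at=ta\quad\text{for all }a\in A.
\]
Consequently $\rann(J)\subseteq\lann(I)$.
\end{proposition}

\begin{proof}
Lemma~\ref{adj} gives a commutative diagram
\[
\begin{CD}
\Hom_\D(A,A^\vee\Lo_AA)@>>>\Hom_\D(A,I^\vee\Lo_AA)@<<<\Hom_\D(A,I^\vee\Lo_AJ)\\
@V{\cong}VV @V{\cong}VV @V{\cong}VV\\
\Hom_{A^e}(A,A)@>>>\Hom_{A^e}(I,A)@<<<\Hom_{A^e}(I,I).
\end{CD}
\]
The horizontal maps on the left are induced by restriction along $\iota$. Those on the right are induced by $j$ and by $\nu(j)=\iota$.

Let $u$ be the canonical isomorphism $A\to A^\vee\Lo_AA$. It corresponds to a bimodule map $A\to A$, that is, to multiplication by a central element. Such a map sends $I$ into $I$, so its restriction to $I$ comes from the lower right corner. Hence there is $\tau\colon A\to I^\vee\Lo_AJ$ in $\D$ with
\[
(1\otimes j)\circ\tau=(\iota^\vee\otimes1)\circ u .
\]
Put $t=H^0(\tau)(1)$. Then $m(t)=\iota$, and $at=ta$ because $H^0(\tau)$ is a bimodule map.

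If $Jb=0$, then $Nb=0$, so $\iota b=m(tb)=0$. Since $(\iota b)(x)=bx$, this says that $bI=0$.
\end{proof}

\begin{theorem}\label{key}
Let $I$ be a stable, right perfect ideal of a twisted Calabi--Yau algebra $A$.
\begin{enumerate}
\item There is a central idempotent $c\in A$ with $I\subseteq cA$ and $\rann(I)=(1-c)A$.
\item Every endomorphism of the left module ${}_AI$ is right multiplication by an element of $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $N$, $m$ and $t$ from Proposition~\ref{lift}, with $J=I$. Choose a semifree resolution $F\to I^\vee$ over $A^e$, so that $N=H^0(F\otimes_AI)$. Evaluation $f\otimes x\mapsto f(x)$ gives chain maps of bimodules
\[
F\otimes_AI\longrightarrow I^\vee\otimes_AI\longrightarrow\mathcal E,
\]
and hence a bimodule map $\mathrm{ev}\colon N\to H^0(\mathcal E)=A$. In the same way, $m$ is induced by $f\otimes x\mapsto fx$. For $f\in I^\vee$ and $x,y\in I$ we have
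\[
(fx)(y)=f(xy)=f(x)y .
\]
Passing to cohomology, we obtain
\begin{equation}\label{mev}
m(n)(y)=\mathrm{ev}(n)\,y\qquad(n\in N,\ y\in I).
\end{equation}

(1) Put $c=\mathrm{ev}(t)$. This element is central, since $t$ commutes with $A$. By \eqref{mev} and $m(t)=\iota$, we have $cy=y$ for all $y\in I$. Thus $I\subseteq cA$ and $1-c\in\rann(I)$.

If $b\in\rann(I)$, then $Nb=0$, so $cb=\mathrm{ev}(tb)=0$. Taking $b=1-c$ shows that $c$ is idempotent. For general $b\in\rann(I)$ we get $b=(1-c)b$.

(2) An endomorphism $g$ of ${}_AI$ induces a left $A$-linear endomorphism $g_*=H^0(1_F\otimes g)$ of $N$, and $g\mapsto g_*$ respects composition. If $r_a$ denotes right multiplication by $a\in A$ on $I$, then $(r_a)_*(n)=na$.

Let $x\in I$. Since $g(yx)=yg(x)$ for all $y\in I$, we have $g\circ r_x=r_{g(x)}$. Therefore
\[
x\,g_*(t)=g_*(xt)=g_*(tx)=t\,g(x).
\]
Applying $\mathrm{ev}$ gives $x\cdot\mathrm{ev}(g_*(t))=c\,g(x)=g(x)$. So $g$ is right multiplication by $\mathrm{ev}(g_*(t))$.
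\end{proof}

\section{Prime factors and zero divisors}

\begin{proof}[Proof of Theorem~\ref{A}]
(1) By symmetry we may assume that $A$ is right noetherian. Tensoring a right module with a finite projective bimodule resolution of $A$ gives a finite projective resolution of that module. So $A$ has finite right global dimension, and every ideal is right perfect.

The prime radical of $A$ is its largest nilpotent ideal. It is therefore stable, and so are its powers. Suppose it is nonzero, and let $I$ be its last nonzero power. Then $I^2=0$, and Theorem~\ref{key}(1) gives
\[
I\subseteq cA\cap\rann(I)=cA\cap(1-c)A=0,
\]
a contradiction. Thus $A$ is semiprime.

Let $P_1,\dots,P_n$ be the minimal primes of $A$. Since $A$ is semiprime, the left and right annihilators of any ideal coincide, and
\[
\ann P_i=\bigcap_{l\ne i}P_l,\qquad \ann\ann P_i=P_i .
\]
Proposition~\ref{lift} gives $\ann P_i\subseteq\ann\nu(P_i)$. Hence $\nu(P_i)\subseteq\ann\ann P_i=P_i$. As $\nu(P_i)$ is prime and $P_i$ is minimal, $P_i$ is stable.

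Theorem~\ref{key}(1) now gives central idempotents $c_i$ with $\ann P_i=(1-c_i)A$. Then $P_i=c_iA$, and $1-c_i\in P_l$ for $l\ne i$. So the $P_i$ are pairwise comaximal. Their intersection is zero, and hence $A\cong\prod_iA/P_i$.

(2) Both maps are injective because $I$ has zero annihilator. They are surjective by Theorem~\ref{key}(2), applied to $A^{\op}$ and to $A$.
\end{proof}

The passage from prime rings to domains is a classical rank argument; compare \cite{Wa}.

\begin{proof}[Proof of Theorem~\ref{B}(1)]
We may assume that $A$ is right noetherian. A connected graded algebra has no idempotents other than $0$ and $1$, so $A$ is prime by Theorem~\ref{A}(1). By Goldie's theorem, $A$ has a simple artinian right quotient ring $Q$.

For a finitely generated right module $M$, let $\rho(M)$ be the length of the $Q$-module $M\otimes_AQ$. The function $\rho$ is additive on exact sequences and positive on nonzero right ideals. A finitely generated graded module $M$ has a finite resolution by finitely generated free modules, so $\rho(M)$ is an integer multiple of $\rho(A)$.

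Let $a\neq0$ be homogeneous. Then $0<\rho(aA)\le\rho(A)$, so $\rho(aA)=\rho(A)$. Hence $\rho(\rann(a))=0$ and $\rann(a)=0$. Thus a product of nonzero homogeneous elements is nonzero. Looking at components of top degree shows that $A$ is a domain.
\end{proof}

\section{The noncommutative Auslander conjecture}

We first prove a general double centralizer theorem.

\begin{theorem}\label{dc}
Let $\Lambda$ be a noetherian twisted Calabi--Yau algebra whose only central idempotents are $0$ and $1$. Let $e\neq0$ be an idempotent such that $\Lambda e\Lambda$ is stable. Then the natural map $\Lambda\to\End\bigl((\Lambda e)_{e\Lambda e}\bigr)$ is an isomorphism.
\end{theorem}

\begin{proof}
By Theorem~\ref{A}(1), $\Lambda$ is prime. So the left module $\Lambda e$ is faithful, and the map is injective.

Let $\varphi$ be a right $e\Lambda e$-linear endomorphism of $\Lambda e$, and put $I=\Lambda e\Lambda$. Define
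\[
\widetilde\varphi\colon I\to I,\qquad \sum_ix_iy_i\longmapsto\sum_i\varphi(x_i)y_i\qquad(x_i\in\Lambda e,\ y_i\in e\Lambda).
\]
To see that this is well defined, suppose that $\sum x_iy_i=0$. For $w\in\Lambda e$ we have $y_iw\in e\Lambda e$, so $\sum\varphi(x_i)y_iw=\varphi(\sum x_iy_iw)=0$. Faithfulness of $\Lambda e$ gives $\sum\varphi(x_i)y_i=0$.

The map $\widetilde\varphi$ is right $\Lambda$-linear and restricts to $\varphi$ on $\Lambda e$. By Theorem~\ref{A}(2), it is left multiplication by an element of $\Lambda$.
\end{proof}

Now let $A$ and $H$ be as in Theorem~\ref{C}. Thus $A$ is a left $H$-module algebra, each $A_i$ is an $H$-submodule, and no nonzero Hopf ideal of $H$ annihilates $A$. The algebra $\Lambda=A\#H$ is a finite $A$-module on both sides, so it is noetherian.

We use the following theorem of Reyes, Rogalski and Zhang \cite[Theorem 0.2 and \S4]{RRZ}; see also \cite{LeM}. For $A$ noetherian AS-regular and $H$ semisimple, $\Lambda$ is twisted Calabi--Yau with $U\cong\Lambda^{\mu_\Lambda}$, where
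\begin{equation}\label{HI}
\mu_\Lambda=\mu_A\,\#\,(\mu_H\circ\Xi_{\hdet}).
\end{equation}
Here $\mu_H$ is a Nakayama automorphism of the Frobenius algebra $H$, the character $\hdet\colon H\to k$ is the homological determinant, and $\Xi_{\hdet}(h)=\sum\hdet(h_{(1)})h_{(2)}$. The homological determinant is \emph{trivial} if it equals the counit $\varepsilon$.

\begin{proof}[Proof of Theorem~\ref{C}]
(1) By Theorem~\ref{A}(1), it suffices to show that a central idempotent $f\in\Lambda$ is $0$ or $1$. Grade $\Lambda$ so that $\Lambda_0=H$. The degree zero component $f_0$ of $f$ is also a central idempotent. The idempotents $f(1-f_0)$ and $f_0(1-f)$ lie in $\Lambda_{>0}$, so they vanish. Thus $f=f_0\in H$.

For $a\in A$, the equation $fa=af$ in $\Lambda$ reads
\[
\sum(f_{(1)}\cdot a)\otimes f_{(2)}=a\otimes f .
\]
So for each $H$-module $V$, the element $f$ acts on the $H$-module $A\otimes V$ as $1\otimes f$. Starting from $V=k$, we find by induction that $f$ acts on every $A^{\otimes n}$ as the scalar $\varepsilon(f)$. In other words, $f-\varepsilon(f)$ lies in the annihilator $J$ of $W=\bigoplus_{n\ge0}A^{\otimes n}$.

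The algebra $H/J\otimes H/J$ acts faithfully on $W\otimes W$, and $J$ annihilates the $H$-module $W\otimes W$. Hence $\Delta(J)\subseteq J\otimes H+H\otimes J$. Also $\varepsilon(J)=0$. A bi-ideal of a finite-dimensional Hopf algebra is a Hopf ideal \cite{Ni}, so $J=0$ by inner faithfulness. Therefore $f=\varepsilon(f)\in\{0,1\}$.

(2) Let $e\in H$ be the integral with $\varepsilon(e)=1$. It is a central idempotent of $H$. The map $a\mapsto a\#e$ identifies $A$ with $\Lambda e$ and $A^H$ with $e\Lambda e$. Under these identifications the Auslander map is the map of Theorem~\ref{dc}.

A finite-dimensional semisimple algebra is symmetric, so $\mu_H$ is inner and fixes $e$. If $\hdet=\varepsilon$, then $\Xi_{\hdet}$ is the identity, and \eqref{HI} gives $\mu_\Lambda(e)=e$. Hence $\Lambda e\Lambda$ is stable, and Theorem~\ref{dc} applies.
\end{proof}

\section{Maximal orders}

In this section $A$ is a noetherian AS-regular algebra of dimension $d$. By Theorem~\ref{B}(1) it has a quotient division ring $Q$, and $\mu$ extends to $Q$. For a nonzero ideal $I$ put
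\[
O_l(I)=\{q\in Q: qI\subseteq I\},\quad O_r(I)=\{q\in Q: Iq\subseteq I\},\quad I^*=\{q\in Q:qI\subseteq A\}.
\]
The algebra $A$ is a maximal order if and only if $O_l(I)=O_r(I)=A$ for every nonzero ideal $I$ \cite[5.1.4]{MR}. Theorem~\ref{A}(2) gives this for stable ideals. We will reduce to that case using Hilbert series.

We need three standard facts. By convention $\GK0=-\infty$.

\smallskip\noindent
\textbf{(F1)} \cite{SteZ} The algebra $A$ has finite GK-dimension. A nonzero finitely generated graded module $M$ has a rational Hilbert series $h_M(z)$, and $\GK M$ is the order of its pole at $z=1$.

\smallskip\noindent
\textbf{(F2)} \cite[Chapter 5]{KL} A bimodule that is finitely generated on both sides has the same GK-dimension on both sides. If $S$ is a prime factor ring of $A$, then a finitely generated $S$-module $M$ is torsion if and only if $\GK M<\GK S$.

\smallskip\noindent
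\textbf{(F3)} \cite[\S\S5, 6, 8]{VdB1}, \cite[\S\S3, 4]{YZ} Let $S=A/I$ for a proper graded ideal $I$. Then $S$ has a balanced dualizing complex $R$. This is a bounded complex of graded $S$-bimodules whose cohomology is finitely generated on both sides. It satisfies $\RHom_S(R,R)\cong S$, and there are isomorphisms of $A$-bimodules
\[
H^{i-d}(R)\cong\Ext^i_{A^{\op}}(S,U^{-1}).
\]

\smallskip
Write $E^i(S)=\Ext^i_{A^{\op}}(S,A)$. By (F3), $E^i(S)\cong U\otimes_AH^{i-d}(R)$. So this graded bimodule is finitely generated on both sides, and
\begin{equation}\label{kill}
\mu(I)\,E^i(S)=0=E^i(S)\,I .
\end{equation}
If $I\neq0$, then $I^*=\Hom_{A^{\op}}(I,A)$ is a graded sub-bimodule of the graded quotient ring of $A$, and $E^1(A/I)\cong I^*/A$.

The next lemma is a standard localization property of dualizing complexes. We include a proof.

\begin{lemma}\label{one}
Let $P$ be a graded prime ideal, $S=A/P$ and $s=\GK S$. Then $\GK E^i(S)<s$ for all but at most one $i$.
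\end{lemma}

\begin{proof}
Let $K$ be the simple artinian quotient ring of $S$. Let $M$ be an $S$-bimodule that is finitely generated on both sides. Its left and right torsion submodules are sub-bimodules, so they coincide by (F2). Hence right multiplication by a regular element of $S$ is injective on $K\otimes_SM$. It is then bijective, because this left $K$-module has finite length. Thus $K\otimes_SM\to K\otimes_SM\otimes_SK$ is an isomorphism. By symmetry, so is $M\otimes_SK\to K\otimes_SM\otimes_SK$.

Apply this to the cohomology of the complex $R$ in (F3). We get $R\otimes_SK\cong K\otimes_SR$ in the derived category of $S$-bimodules. Since $K$ is flat and $R$ is bounded with finitely generated cohomology,
\[
K\cong\RHom_S(R,R)\otimes_SK\cong\RHom_S(R,R\otimes_SK)\cong\RHom_K(K\otimes_SR,\,K\otimes_SR).
\]
Over $K$, every bounded complex is isomorphic in the derived category to the sum of its shifted cohomology modules, and there is a nonzero map between any two nonzero modules. So $K\otimes_SR$ has cohomology in only one degree. The other cohomology modules of $R$ are torsion, and (F2) gives the result.
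\end{proof}

\begin{lemma}\label{stable}
Let $P$ be maximal among the nonzero graded ideals with $P^*\ne A$. Then $\mu(P)=P$.
\end{lemma}

\begin{proof}
Suppose that $I,J\supsetneq P$ are graded ideals with $IJ\subseteq P$, and let $q\in P^*$. Then $qI\subseteq J^*=A$, so $q\in I^*=A$. This contradicts $P^*\ne A$. Hence $P$ is prime. Put $S=A/P$, $s=\GK S$ and $E^i=E^i(S)$.

We claim that $\GK E^1=s$. Otherwise $E^1=P^*/A$ is a torsion right $S$-module. It is finitely generated on the left, so a single regular element of $S$ annihilates it on the right. Its right annihilator in $A$ is then a graded ideal $P_1\supsetneq P$ with $P^*\subseteq P_1^*$. This contradicts the maximality of $P$ and proves the claim. By Lemma~\ref{one},
\begin{equation}\label{small}
\GK E^j<s\qquad(j\ge2).
\end{equation}

Now suppose that $\mu(P)\ne P$. Then $P\neq A_{>0}$, so $s\ge1$. The ideals $P$ and $\mu(P)$ have the same Hilbert series, so $P+\mu(P)\supsetneq P$. By \eqref{kill}, this larger ideal annihilates $S\otimes_AE^1=E^1/PE^1$ on the left. So (F2) gives
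\begin{equation}\label{small1}
\GK(S\otimes_AE^1)<s .
\end{equation}

Let $L\to S$ be a finite resolution by finitely generated graded free right $A$-modules. The isomorphism $\RHom_{A^{\op}}(S,S)\cong L\otimes_AS^\vee$ gives a spectral sequence of finitely generated graded right $A$-modules
\[
\Tor^A_p(S,E^j)\Longrightarrow\Ext^{j-p}_{A^{\op}}(S,S).
\]
The term $\Tor_p^A(S,E^j)$ is a subquotient of a finite sum of shifts of $E^j$. If $j-p\ge1$, then either $j\ge2$ or $(p,j)=(0,1)$. By \eqref{small} and \eqref{small1}, the module $\Ext^i_{A^{\op}}(S,S)$ therefore has GK-dimension less than $s$ for every $i\ge1$. Since $\Hom_{A^{\op}}(S,S)=S$, fact (F1) shows that
\[
\chi(z)=\sum_i(-1)^i\,h_{\Ext^i_{A^{\op}}(S,S)}(z)
\]
has a pole of order exactly $s$ at $z=1$.

On the other hand, write $L_i=\bigoplus_nA(-n)^{\beta_{in}}$ and $\beta(z)=\sum_{i,n}(-1)^i\beta_{in}z^n$. Computing with the complex $\Hom_{A^{\op}}(L,S)$ gives
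\[
\chi(z)=\beta(z^{-1})\,h_S(z).
\]
Since $P\neq0$, we have $\beta(1)=\dim_Q(S\otimes_AQ)=0$. So the pole of $\chi$ at $z=1$ has order less than $s$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(2)]
By symmetry it suffices to prove that $O_l(I)=A$ for every nonzero ideal $I$.

\emph{Graded ideals.} Suppose that some nonzero graded ideal $I$ has $O_l(I)\ne A$, and choose $I$ maximal with this property. Since $O_l(I)\subseteq I^*$, the ideal $I$ is contained in an ideal $P$ as in Lemma~\ref{stable}. Then $\mu(P)=P$, so \eqref{kill} gives $PP^*\subseteq A$. Thus $IP^*$ is a graded ideal of $A$ containing $I$, and $O_l(IP^*)\supseteq O_l(I)$. By maximality, $IP^*=I$.

Let $B\supsetneq A$ be the subring of $Q$ generated by $P^*$. Then $\mu(B)=B$ and $IB=I$. The conductor
\[
C=\{a\in A:aB\subseteq A\}
\]
is therefore a stable ideal of $A$. It is nonzero because it contains $I$, and it satisfies $CB\subseteq C$. Theorem~\ref{A}(2) gives $B\subseteq O_r(C)=A$, a contradiction.

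\emph{Arbitrary ideals.} For $0\ne a\in A$, let $\operatorname{in}(a)$ be its component of top degree, and let $\deg a$ be that degree. Since $A$ is a graded Ore domain, these extend to $Q\setminus\{0\}$ by
\[
\operatorname{in}(ab^{-1})=\operatorname{in}(a)\operatorname{in}(b)^{-1},\qquad\deg(ab^{-1})=\deg a-\deg b .
\]
The map $\operatorname{in}$ is multiplicative, and $q-\operatorname{in}(q)$ is zero or has smaller degree than $q$.

Let $I$ be a nonzero ideal, and let $\operatorname{in}(I)$ be the graded ideal spanned by the top components of its elements. If $0\ne q\in O_l(I)$, then $\operatorname{in}(q)\in O_l(\operatorname{in}(I))=A$. In particular $\deg q\ge0$ and $q-\operatorname{in}(q)\in O_l(I)$. Induction on the degree gives $q\in A$.
\end{proof}

\section{Two examples}

\begin{example}[Stability is needed in Theorem~\ref{A}(2)]
Suppose that $\operatorname{char}k\ne2$, and let $G=\mathbb Z/2$ act on $k[x]$ by $x\mapsto-x$. The algebra $\Lambda=k[x]\#kG$ is prime, noetherian and twisted Calabi--Yau. The $k[x^2]$-linear map with $1\mapsto0$ and $x\mapsto1$ has degree $-1$, so it is not in the image of the Auslander map. Let $e$ be the normalized integral of $kG$. By the proof of Theorem~\ref{dc}, the map $\Lambda\to\End(I_\Lambda)$ is not surjective for $I=\Lambda e\Lambda$.
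\end{example}

\begin{example}[A finiteness hypothesis is needed in Theorem~\ref{B}]\label{ex:zero}
Let $V$ have basis $a,b,m,p,q,z$. Let $\omega\in V^{\otimes3}$ be the sum of all cyclic rotations of the five words
\[
amp,\quad bap,\quad mbp,\quad bqq,\quad zaq .
\]
Then $\omega=\sum_xx\,r_x=\sum_xr_x\,x$, where $x$ runs over the basis and
\begin{align*}
r_a&=mp+pb+qz,& r_b&=ap+pm+qq,& r_m&=bp+pa,\\
r_p&=am+ba+mb,& r_q&=bq+qb+za,& r_z&=aq .
\end{align*}
Let $\mathcal R$ be the span of the $r_x$, and let $A=T(V)/(\mathcal R)$. Since $aq=0$, the algebra $A$ is not a domain. We show that it is Koszul and AS-regular of dimension $3$.

Use the degree-lexicographic order with $a>b>m>p>q>z$. The leading words of the relations are $mp$, $ap$, $bp$, $am$, $bq$ and $aq$. Their only overlap is $amp$. The two expressions for $\omega$ give
\[
a\,r_a-r_p\,p=\sum_{x\ne p}r_x\,x-\sum_{x\ne a}x\,r_x ,
\]
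and every word in every summand on the right is smaller than $amp$. So the overlap is resolvable, and the $r_x$ form a Gr\"obner basis by the diamond lemma \cite{Be}.

It follows that $A$ is Koszul, and that its Koszul dual $A^!$ has a basis indexed by the words all of whose subwords of length two are leading words \cite[Chapter 4]{PP}. Thus $A^!$ has dimensions $1,6,6,1$, and $A$ has global dimension $3$. The spaces $A^!_1$, $A^!_2$ and $A^!_3$ are dual to $V$, $\mathcal R$ and $k\omega$. The products $A^!_1\times A^!_2\to A^!_3$ and $A^!_2\times A^!_1\to A^!_3$ are given by evaluation on $\omega$. They are nondegenerate because the $r_x$ form a basis of $\mathcal R$. So $A^!$ is Frobenius.

A Koszul algebra of finite global dimension is AS-regular if and only if its Koszul dual is Frobenius \cite[Proposition 5.10]{Sm}. Hence $A$ is AS-regular. Its Hilbert series is $1/\bigl((1-t)(1-5t+t^2)\bigr)$, so it has exponential growth.
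\end{example}

\end{document}
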